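\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\A{\mathbb A}
\def\PP{\mathbb P}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cO{\mathcal O}
\def\g{\mathfrak g}
\def\hX{\widehat X}
\def\hT{\widehat T}
\def\hF{\widehat F}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Decomposition of log canonical pairs]{The Bogomolov--Beauville--Yau decomposition\\ for projective log canonical pairs\\ with trivial first Chern class}
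\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We extend the decomposition theorem to projective log canonical pairs $(X,\Delta)$ with $K_X+\Delta\equiv0$ and arbitrary rational coefficients. Up to a finite cover and to modifications of the reduced boundary, such a pair is a product of a compactified semi-abelian variety and of irreducible pairs if and only if its orbifold tangent sheaf is polystable. This condition holds for all klt pairs, and the product is biregular whenever $\lfloor\Delta\rfloor=0$. Without any hypothesis, a finite cover is a tower of fibrations whose fibres are irreducible or covered by semi-abelian pairs. The irreducible pairs have holonomy $SL$ or $Sp$, apart from flat ones, which have a non-standard coefficient and dimension at most $4$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a projective variety $X$ with klt singularities and $K_X\equiv0$, the decomposition theorem provides a quasi-\'etale cover which is the product of an abelian variety and of irreducible Calabi--Yau and symplectic varieties. It is due to H\"oring and Peternell \cite{HP}, after \cite{GGK} and \cite{Dru}, and extends the smooth case (\cite{Bog}, \cite{Bea}). Campana's proof \cite{Cam}, which is our model, has three steps. A singular Ricci-flat metric splits $T_X$ into holonomy factors, which are flat or of type $SU$ or $Sp$. These factors are shown to be algebraic foliations. Complementary algebraic foliations then define a product.

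In the klt setting, the theorem has since been extended to K\"ahler spaces \cite{BGL} and completed by results on fundamental groups \cite{FGSW}. It has also been extended to pairs (\cite{MW}, \cite{MWWZ}), where a rationally connected factor appears and is not decomposed further.

For log canonical singularities the theorem is false, and the tangent sheaf need not be polystable \cite{BFPT}. Positive results on the (quasi-)Albanese map are found in \cite{Ros} and \cite{Zhu}. The work closest to ours is Guenancia's \cite{Gue}. He defines irreducible Calabi--Yau and symplectic pairs with reduced boundary, and shows that a log smooth pair with stable logarithmic tangent bundle is of one of these two types if its dimension is at most $9$. He also raises the problem of describing how general pairs are made of irreducible ones.

We solve this problem for projective pairs, with arbitrary rational coefficients. We first show that the failure of polystability is the only obstruction to a product decomposition (Theorem \ref{product}). In particular, a log canonical variety with $K_X\equiv0$ has a quasi-\'etale cover which is a product as above if and only if $T_X$ is polystable. Klt pairs are always polystable, so their rationally connected factor decomposes too. We determine the holonomy of the irreducible factors in every dimension (Theorem \ref{irred}), which removes the bound $9$ in the projective case (Corollary \ref{logsmooth}). We then show that in general the product is replaced by a tower of fibrations (Theorem \ref{tower}). We do not treat the K\"ahler case.

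The three steps above are kept, but no Ricci-flat metric is used. As in \cite{Dru} and \cite{Gue}, holonomy means the algebraic holonomy of \cite{BK}. The main point is a substitute for Berger's list: an irreducible holonomy group other than $SL$ or $Sp$ would define a canonical connection, whose geodesics in the highest weight directions would be affine lines avoiding the boundary.

\section{The polystable case}

A \emph{Calabi--Yau pair} is a log canonical pair $(X,\Delta)$ with $K_X+\Delta\equiv0$, where $X$ is a normal connected complex projective variety and $\Delta\geq0$ is a $\Q$-divisor. We put $n=\dim X$ and $D=\Supp\Delta$. The log discrepancy of a prime divisor $P$ over $X$ is $a(P)$, and $P$ is an \emph{lc place} if $a(P)=0$. By \cite{Gon13} we have $K_X+\Delta\sim_\Q0$, so $-\Delta$ is the divisor of a multivalued $n$-form $\omega$. Here a \emph{multivalued} tensor is a rational tensor multiplied by a root of a rational function.

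Two Calabi--Yau pairs are \emph{equivalent} if they are related by a crepant birational map which, together with its inverse, contracts only lc places. A \emph{dlt model} is an equivalent $\Q$-factorial dlt pair mapping to $X$. It can be chosen to contain any given finite set of lc places (\cite{Kol13}, \S1.4).

A coefficient is \emph{standard} if it is $1-1/m$ with $m\in\{1,2,\dots,\infty\}$. A \emph{cover} of $(X,\Delta)$ is a finite surjective map $\pi:X'\to X$, with $X'$ normal and connected, which ramifies in codimension one only over divisors with a standard coefficient $1-1/m$, and with indices dividing $m$ (no condition if $m=\infty$). We define $\Delta'$ by $K_{X'}+\Delta'=\pi^*(K_X+\Delta)$. The cover is \emph{mild} if it ramifies only over divisors of coefficient $1/2$ or $1$. If $\Delta=0$, both notions mean quasi-\'etale. Covers and mild covers can be composed, and are transported by equivalences.

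A \emph{distribution} is a saturated subsheaf $F\subset T_X$. We keep the same letter for it on birational models and on covers. A prime divisor is \emph{invariant} if $F$ is tangent to it, and \emph{transverse} otherwise. Let $K_F=-c_1(F)$, and let $\Delta_F$ be the transverse part of $\Delta$. Fix an ample divisor $H$. We say that $F$ is \emph{null} if
$$(K_F+\Delta_F)\cdot H^{n-1}=0,$$
and \emph{minimal} if it is minimal among the nonzero null distributions. The pair is \emph{stable} if $T_X$ is minimal. It is \emph{polystable} if each null distribution has, at the generic point, a null complement. We shall see that these notions do not depend on $H$. If $\Delta$ is reduced, they are the usual slope stability and polystability of $T_X(-\log\Delta)$.

Finally, a Calabi--Yau pair is \emph{semi-abelian} if $X$ is an equivariant compactification of a semi-abelian variety and $\Delta$ is the sum of the prime divisors outside the open orbit. It is \emph{irreducible} if all its covers are stable and none is semi-abelian. The last condition matters only for curves.

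\begin{theorem}\label{product}
Let $(X,\Delta)$ be a Calabi--Yau pair.
\begin{enumerate}
\item It is polystable if and only if it has a cover equivalent to a product
$$(A,\Delta_A)\times\prod_j(Y_j,\Delta_j)$$
of a semi-abelian pair and of irreducible pairs.
\item If it is polystable and $\lfloor\Delta\rfloor=0$, then some cover is isomorphic to such a product, with $A$ an abelian variety and $\Delta_A=0$.
\item If it is klt, then it is polystable.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{irred}
Let $(X,\Delta)$ be irreducible of dimension $n\geq2$. Let $G$ be the restricted holonomy group of the orbifold tangent sheaf of a dlt model (see \S\ref{snull} and \S\ref{shol}).
\begin{enumerate}
\item If the coefficients of $\Delta$ are standard, then $G=SL_n$ or $G=Sp_n$. There is a cover with reduced boundary on which, and on all covers of which, the algebra of reflexive logarithmic forms is generated by a volume form (if $G=SL_n$) or by a symplectic form (if $G=Sp_n$).
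\item Otherwise either $G=SL_n$, or $G=\{1\}$ and $n\leq4$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $X$ klt and $\Delta=0$, these two statements give the theorem of \cite{HP} and \cite{Cam}, the factors being defined by their forms. Examples which are not klt, or have non-standard coefficients, are given in \S\ref{sex}.
\end{remark}

\subsection{Null foliations}\label{snull}

Let $\gamma:\hX\to X$ be a finite Galois morphism with group $\Gamma$ and $\hX$ normal. It is \emph{adapted} if $\gamma^*\Delta$ is integral; it need not be a cover in the above sense. The \emph{orbifold tangent sheaf} $\hT\subset\gamma^{[*]}T_X$ of \cite{CP} is the reflexive sheaf generated by
$$z^c\partial_z,\ \partial_{w_2},\dots,\partial_{w_n}$$
above the general point of a prime divisor $P=\{z=0\}$ of coefficient $c$. This description gives the following properties.

\begin{enumerate}
\item[(i)] The saturated $\Gamma$-invariant subsheaves $\hF\subset\hT$ correspond to the distributions $F$, and $c_1(\hF)=-\gamma^*(K_F+\Delta_F)$.
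\item[(ii)] The $\Gamma$-invariant sections of $\hF$ form the sheaf $\cF:=F\cap T_X(-\log D)$. If $\Delta_F$ is reduced, then $\hF=\gamma^{[*]}\cF$.
\item[(iii)] A pair and its crepant pull-back by a finite map have the same $\hT$ on a common $\hX$. So $K_F+\Delta_F$ commutes with such pull-backs.
\item[(iv)] Let $x$ be a general point of a divisor above $P$. A generator of its inertia group acts on the fibre $\hF_x$ trivially if $P$ is invariant. If $P$ is transverse, it acts as ${\rm diag}(\zeta,1,\dots,1)$, where the order of $\zeta$ is the denominator of $c$.
\end{enumerate}

For a multivalued tensor $\tau$ and a prime divisor $P$ over $X$, let $\nu_P(\tau)$ be the order of $\tau$ along $P$ in frames built from $T(-\log P)$. Thus $\nu_P(\omega)=a(P)$. Finite pull-back multiplies $\nu_P$ by the ramification index. A form is \emph{logarithmic} if $\nu_P\geq0$ for all $P$. Since $\omega$ is logarithmic, $X_{\rm reg}\setminus D$ has nonnegative logarithmic Kodaira dimension. Hence:
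\begin{equation}\label{noA1}
X_{\rm reg}\setminus D\ \text{is not covered by nonconstant images of }\A^1.
\end{equation}

\begin{proposition}\label{null}
For every distribution $F$ we have $(K_F+\Delta_F)\cdot H^{n-1}\geq0$. If $F$ is null, of corank $q$, then:
\begin{enumerate}
\item $K_F+\Delta_F\sim_\Q0$ on every pair equivalent to $(X,\Delta)$.
\item $F$ is the kernel of a closed logarithmic multivalued $q$-form $\eta_F$ with divisor $-(\Delta-\Delta_F)$. In particular $F$ is a foliation.
\end{enumerate}
\end{proposition}

We shall write $\eta_F=\iota_{v_F}\omega$, where $v_F$ is a multivalued section of $\det F$ with divisor $\Delta_F$. The proof uses an extension lemma, which we reduce to \cite{GKKP}. For klt pairs with standard coefficients, compare \cite{Nun}.

\begin{lemma}\label{ext}
Let $Y$ be an affine klt variety and $f$ a nonzero regular function such that $(Y,\frac1m\dv f)$ is log canonical. Let $\alpha$ be a reflexive $q$-form such that $\alpha\wedge df/f$ is regular on $Y_{\rm reg}$. Then $f^{-1/m}\alpha$ has at most logarithmic poles along all divisors centred on $Y$. If the pair is klt, this form is regular on a resolution of $\{t^m=f\}$.
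\end{lemma}

\begin{proof}
Replacing $f$ by a power, we may assume $m\geq4$. On $Y\times\A^{m-1}$, consider the ideal $\mathfrak a=(f,u_1^m,\dots,u_{m-1}^m)$. The boundary $\frac1m\dv f+\sum_i\{u_i=0\}$ is log canonical. So the log discrepancy of a divisor $P$ over $Y\times\A^{m-1}$ is at least
$$\tfrac1m\Big(\ord_Pf+\sum_i\ord_Pu_i^m\Big)\geq\ord_P\mathfrak a.$$
In the klt case it is strictly larger than $\ord_P\mathfrak a$.

Let $W$ be defined by a general linear combination of the generators of $\mathfrak a$. After rescaling the $u_i$, we have $W=\{f=g\}$ with $g=\sum u_i^m$. It is Cohen--Macaulay and smooth in codimension one, hence normal. By Bertini's theorem and adjunction, $W$ is log canonical, and klt in the klt case.

Let $\theta$ be the contraction of $du=du_1\wedge\dots\wedge du_{m-1}$ with the Euler field. Since $dg\wedge\theta=mg\,du$, we can write $\theta=dg\wedge\theta_1+g\theta_2$ locally outside $u=0$. On $W$ this gives $\theta/f=df/f\wedge\theta_1+\theta_2$, so $\beta=\alpha\wedge\theta/f$ is regular in codimension one. By \cite{GKKP}, Theorems 1.4 and 1.5, $\beta$ extends to log resolutions of $W$ with logarithmic poles, and without poles in the klt case.

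Now pull $\beta$ back by the dominant morphism
$$\{t^m=f\}\times\{g=1\}\to W,\qquad (y,t,u)\mapsto(y,tu).$$
The result is $t^{-1}\alpha\wedge\theta$. As $\theta$ is a volume form on $\{g=1\}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{null}]
\emph{Step 1.} Let $Y\to X$ be any dlt model, and $\mu:\widetilde X\to X$ a log resolution dominating $Y$. Let $\widetilde\Delta$ be the strict transform of $\Delta$ plus the reduced exceptional divisor. Then $K_{\widetilde X}+\widetilde\Delta$ is $\Q$-effective. By \cite{CP}, Theorem 1.3, quotients of the orbifold cotangent bundle have nonnegative degree on all movable classes. So $K_F+\widetilde\Delta_F$ is pseudo-effective \cite{BDPP}, which gives the inequality.

Assume that $F$ is null. A closed positive current in the class $K_F+\widetilde\Delta_F$ has zero mass against $\mu^*H^{n-1}$, so it is an effective $\mu$-exceptional $\R$-divisor. From now on we work on $Y$, and still call $\Delta$ its boundary. There $K_F+\Delta_F\equiv E$, with $E\geq0$ exceptional over $X$.

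\emph{Step 2: $E=0$.} Otherwise some component $P$ of $E$ is covered by curves on which $E$ is negative (\cite{BCHM}, Lemma 3.6.2). It thus suffices to show that $(K_F+\Delta_F)|_P$ is pseudo-effective for each component $P$ of $\lfloor\Delta\rfloor$.

With the different $\Delta_P$, the pair $(P,\Delta_P)$ is Calabi--Yau. Where $Y$ and $P$ are smooth, we have the exact sequence
$$0\to\cO_P\to T_Y(-\log P)|_P\to T_P\to0.$$
The sheaf $F\cap T_Y(-\log P)$, of rank $r$, thus induces a distribution $F_P$ on $P$, of rank $r$ or $r-1$. A local generator $v$ of its determinant gives a regular section $v_P\neq0$ of $\det F_P$: we project $v|_P$ in the first case, and divide it by the section $1$ of $\cO_P$ in the second. This defines a $\Q$-divisor $R$ with
$$(K_F+\Delta_F)|_P\sim_\Q K_{F_P}+(\Delta_P)_{F_P}+R.$$
By Step 1 applied to $P$, we only need $R\geq0$.

Let $Q\subset P$ be a prime divisor. By (iii), we may pass to the index one cover of the divisor $P$ near the generic point of $Q$. Then $P$ is Cartier, and normal since $(Y,P)$ is plt. So $P$ and $Y$ are smooth there. Write $\Delta=P+\sum c_jD_j$ and $D_j|_P=m_jQ$, so that $\sum c_jm_j\leq1$. Let $k\geq0$ be the order of $v_P$ along $Q$. The coefficient of $Q$ in $R$ is
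$$k+\sum_{D_j\ \rm transverse}c_jm_j-\varepsilon\sum_jc_jm_j,$$
where $\varepsilon=1$ if $Q$ is transverse to $F_P$, and $\varepsilon=0$ otherwise. This can be negative only if $\varepsilon=1$, $k=0$, and some $D_j=\{g=0\}$ containing $Q$ is invariant. But then $\iota_{dg/g}v$ is a regular section of $\Lambda^{r-1}T_Y(-\log P)$, and so $\iota_{dg/g}v_P$ is regular. Since $k=0$, this says that $Q$ is invariant, a contradiction.

\emph{Step 3.} Put $\Theta=\Delta-\Delta_F$ and $U=Y_{\rm reg}\setminus\Supp(\Theta+\lfloor\Delta\rfloor)$. By Step 2, for some $M\in\Pic^0(Y)$, the distribution $F$ is the kernel of an $M$-valued multivalued $q$-form $\eta$ with divisor $-\Theta$. Its monodromy is a character $\chi$ of $\pi_1(U)$ of finite order. On a local index one cover of $\det(T_Y/F)$ we have $\eta=f^{-1/m}\alpha$ as in Lemma \ref{ext}, because $\Theta$ is invariant. Hence $\eta$ is logarithmic. We also note:

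\begin{enumerate}
\item[$(*)$] A logarithmic $q$-form, regular on $U$ and with monodromy $\chi$, is a section of $\Lambda^{[q]}\hT^*$, if $\hX$ is chosen to trivialise $\chi$. Indeed, along a divisor $P=\{z=0\}$ of coefficient $0<c<1$, it lies in $\Omega^q$ if $P$ is transverse, and in $z^{1-c}\Omega^q(\log P)$ if $P$ is invariant.
\end{enumerate}

Let $\overline U$ be a simple normal crossing compactification of $U$ mapping to $Y$, and $\overline\chi$ the canonical extension of $\chi$, with residues in $[0,1)$. View each $M'\in\Pic^0(Y)$ as a unitary local system on $\overline U$. For unitary local systems the logarithmic Hodge spectral sequence degenerates at $E_1$ \cite{Tim}. So global logarithmic forms are closed, and
$$b(M'):=\dim H^q(U,\chi\otimes M')=\sum_ih^i\big(\overline U,\Omega^{q-i}(\log)\otimes\overline\chi\otimes M'\big).$$
The term $i=0$ is nonzero for $M'=M$. It is nonzero for only finitely many $M'$. Indeed, by $(*)$, $\gamma^*M'^{-1}$ is then a Jordan--H\"older factor of $\Lambda^{[q]}\hT^*$, which is semistable of degree zero by Step 1, and $\gamma^*$ has finite kernel on $\Pic^0(Y)$. All terms are upper semicontinuous, so $M$ is an isolated point of $\{M':b(M')\geq b(M)\}$.

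By \cite{BW}, the cohomology jump loci in $\Hom(\pi_1(U),\C^*)$ are finite unions of torsion translates of subtori. Let $T$ be a subtorus whose translate in the locus $\{\dim H^q\geq b(M)\}$ contains $\chi\otimes M$. Its preimage in the compact group $\Pic^0(Y)$ is discrete, hence finite, and it contains a power of $M$. So $M$ is torsion.\footnote{This use of jump loci follows \cite{CKP}.} We can therefore take $M$ trivial. Then $K_F+\Delta_F\sim_\Q0$ on $Y$, and $\eta_F:=\eta$ is closed.

Finally, any pair equivalent to $(X,\Delta)$ is the image of a suitable dlt model $Y$ by a birational contraction, and $\Q$-linear triviality pushes forward.
\end{proof}

So $\hT$ is semistable of degree zero, and sums and intersections of null distributions are null. Being null does not depend on $H$, and is preserved by equivalences and covers.

The pair is polystable if and only if $T_X$ is generically a direct sum of minimal distributions, and if and only if $\hT$ is polystable. (The socle of $\hT$ is $\Gamma$-invariant, and projectors can be averaged over $\Gamma$.) By (iii), a pair and any of its covers are therefore simultaneously polystable.

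If $F_1$ and $F_2$ are complementary null distributions, then $\hT=\hF_1\oplus\hF_2$, by comparing degrees. In view of (ii) and of the local frames of $\hT$, this gives:
\begin{equation}\label{compl}
\begin{gathered}
T_X(-\log D)=\cF_1\oplus\cF_2,\ \text{and each prime divisor}\\
P\not\subset\lfloor\Delta\rfloor\ \text{of $X$ is transverse to $F_1$ or to $F_2$.}
\end{gathered}
\end{equation}

\subsection{Restricted holonomy}\label{shol}

Let $E$ be a stable reflexive sheaf with trivial determinant on a normal projective variety $X$, and $V$ its fibre at a smooth point where it is locally free. An open set is \emph{big} if its complement has codimension at least $2$. By \cite{BK}, \S2, there is a canonical reductive group $G\subset SL(V)$, the \emph{holonomy group}, with the following properties.

\begin{enumerate}
\item[(H1)] The structure group of $E$ reduces to $G$ over a big smooth open set $X^\circ$. Direct summands of the reflexive tensor powers of $E$ and $E^*$ correspond to $G$-submodules, and sections to $G$-invariants.
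\item[(H2)] On a very general complete intersection curve $C$ of large degree, $E$ is stable, and its Narasimhan--Seshadri representation has Zariski dense image in $G$.
\end{enumerate}

The quotient $G/G^0$ defines a quasi-\'etale cover, on which the structure group reduces to $G^0$. If $G$ is connected, then by (H2) every finite pull-back of $E$ is stable with the same holonomy. We call $G^0$ the \emph{restricted holonomy}. A sheaf which becomes trivial after a finite pull-back is said to have restricted holonomy $\{1\}$.

Assume that $G$ is connected. Being irreducible and contained in $SL(V)$, it is semisimple. It has a unique closed orbit in the space of lines of $V$. Let $\pi:Z\to X^\circ$ be the associated bundle, and $\cO_Z(-1)\subset\pi^*E$ the tautological line bundle. The next lemma is a variant for $Z$ of the non-pseudo-effectivity theorems of \cite{HP} and \cite{CCP}.

\begin{lemma}\label{flag}
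Let $(X,\Delta)$ be a Calabi--Yau pair with $X$ klt, and let $E$ have connected holonomy $G\neq\{1\}$. For no choice of the big open set $X^\circ$ does $\cO_Z(1)$ carry a singular metric with semipositive curvature.
\end{lemma}

\begin{proof}
Such a metric is a plurisubharmonic function $\psi\not\equiv-\infty$ on the nonzero vectors of $\cO_Z(-1)$, with $\psi(tv)=\psi(v)+\log|t|^2$. We show that it makes $E$ unitary flat.

Let $(C_s)_{s\in S}$ be the family of smooth complete intersection curves of a fixed large degree, contained in $X^\circ$, on which $E$ is stable. Let $h_s$ be the flat hermitian metric on $E|_{C_s}$ of determinant $1$. It depends smoothly on $s$.

Take $s$ very general. The function $\psi(v)-\log h_s(v,v)$ on the compact manifold $\pi^{-1}(C_s)$ is upper semicontinuous, and subharmonic along the leaves of the flat connection. It is thus constant on a leaf through a point where it is maximal. This leaf is dense: by (H2), the closure of the monodromy is a maximal compact subgroup of $G$, and so acts transitively on the closed orbit. The function is therefore constant, possibly equal to $-\infty$.

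For almost all triples $(s,s',y)$ with $y\in C_s\cap C_{s'}$, the forms $h_s$ and $h_{s'}$ are thus proportional on the cone over $Z_y$. This cone is irreducible and spans $E_y$. Polarising, we find that the two forms are proportional on $E_y$, hence equal. By continuity they are equal for all triples.

The evaluation map of the family of curves is a submersion onto a big open set. So the $h_s$ come from a smooth metric on $E$ over this set. Its curvature vanishes on the tangent lines to the $C_s$, hence identically. We obtain a representation of $\pi_1(X_{\rm reg})$ whose Zariski closure contains $G$.

However, linear representations of $\pi_1(X_{\rm reg})$ have virtually abelian image. Indeed, as $X$ is klt, after a quasi-\'etale cover they all factor through $\pi_1(X)$ (\cite{GKP}, Theorems 1.5 and 1.14). This group is a quotient of $\pi_1(R)$, where $R$ is a smooth model of the rational quotient of a resolution of $X$ (\cite{Kol93}, Theorem 5.2). A non-uniruled rational image of a log canonical pair with $-(K_X+\Delta)$ nef has Kodaira dimension zero \cite{Zha}, so $\kappa(R)=0$. Linear representations of $\pi_1(R)$ are then virtually abelian (\cite{Cam04}, Theorems 5.1 and 7.8). This is a contradiction.
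\end{proof}

We can now replace Berger's list. Prolongations and highest weight cones of $G$-structures were used on uniruled manifolds in \cite{HM}.

\begin{lemma}\label{berger}
Let $(X,\Delta)$ be a Calabi--Yau pair with $X$ klt, and $F$ a null foliation of rank $r\geq2$ with $\Delta_F$ reduced. Assume that $\cF$ is stable, with trivial determinant and connected holonomy $G$. Then $G=SL_r$ or $G=Sp_r$.
\end{lemma}

\begin{proof}
Let $\g={\rm Lie}(G)$, and let $\delta:V^*\otimes\g\to\Lambda^2V^*\otimes V$ be the antisymmetrisation. By the theorem of Cartan and Kobayashi--Nagano \cite{KN}, an irreducible complex linear Lie algebra with $\ker\delta\neq0$ is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$, or contains the scalars. So we assume that $\delta$ is injective, and seek a contradiction. Choose a $G$-invariant complement $N$ of its image.

Shrink $X^\circ$ so that $D$ is smooth there and $\cF$ is a subbundle of $T_X(-\log D)$. Consider partial connections $\nabla$ on $\cF$ along $\cF$ which preserve the $G$-structure. They exist \'etale locally. Since $\cF$ is closed under the bracket, they have a torsion $\nabla_uv-\nabla_vu-[u,v]$. Adding a section $A$ of $\cF^*\otimes\g$ to $\nabla$ adds $\delta A$ to the torsion. Exactly one of them thus has torsion in $N$, and it is defined on all of $X^\circ$.

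This connection lifts $\pi^*\cF$ into $T_Z(-\log\pi^{-1}D)$. The image of $\cO_Z(-1)$ spans a rank one foliation $\cG$ on $Z$, whose general leaves are not contracted by $\pi$. Let $\overline Z\supset Z$ be a smooth projective compactification such that $B=\overline Z\setminus\pi^{-1}(X^\circ\setminus D)$ is a divisor. On $Z$, the class of $\cO_Z(1)$ is the sum of $K_\cG+B_\cG$ and of an effective divisor. By Lemma \ref{flag}, $K_\cG+B_\cG$ is not pseudo-effective, and so neither is $K_\cG$.

By \cite{CP}, Theorem 1.1, a foliation with positive minimal slope on some movable class has algebraic leaves, with rationally connected general closures. The general leaves of $\cG$ are therefore rational curves.

Suppose that the normalised closure of a general leaf has two points over $B$. After a finite Galois base change of the space of leaves, there is a rational function $t$ whose divisor on the generic leaf is the difference of these points. Let $u$ generate $\cG\cap T_{\overline Z}(-\log B)$ at the generic point of a prime divisor $P\subset\overline Z$. Then $u(t)/t$ is regular along each divisor above $P$. Indeed, either $u$ is tangent to $P$ and lifts to a logarithmic vector field, or $P$ is transverse and not in $B$, in which case the base change is \'etale and $t$ is a unit there. The product of the conjugates of $dt/t$ is thus a nonzero section of a multiple of $K_\cG+B_\cG$, which is impossible.

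So the general leaf has at most one point over $B$. Projecting to $X$ contradicts \eqref{noA1}.
\end{proof}

\begin{corollary}\label{logsmooth}
Let $X$ be smooth projective of dimension $n\geq2$, and $\Delta\neq0$ a reduced simple normal crossing divisor with $K_X+\Delta\sim0$. If $T_X(-\log\Delta)$ is stable, its holonomy is $SL_n$ or $Sp_n$. The pair is thus irreducible Calabi--Yau or irreducible symplectic in the sense of \cite{Gue}.
\end{corollary}

\begin{proof}
The manifold $X$ is uniruled. Its rational quotient $R$ has pseudo-effective canonical class \cite{BDPP}. So $\Omega^1_R$ generates a subsheaf of $\Omega^1_X(\log\Delta)$ of nonnegative degree and of rank less than $n$. By stability $R$ is a point. Then $X$ is simply connected, the holonomy is connected, and Lemma \ref{berger} applies.
\end{proof}

Fractional coefficients give pseudo-reflections, by (iv). We use them as in the study of hypergeometric groups \cite{BH}.

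\begin{proposition}\label{hol}
Let $(X,\Delta)$ be $\Q$-factorial dlt, and let $F$ be a null foliation of rank $r\geq2$ which is minimal on every mild cover. Then one of the following holds.
\begin{enumerate}
\item[(a)] $\hF$ is stable for every adapted morphism, and its restricted holonomy is $SL_r$ or $Sp_r$. It is $SL_r$ if some component of $\Delta_F$ has a coefficient other than $1/2$ and $1$.
\item[(b)] Such a component exists, $r\leq4$, and $\hF$ is trivial for some adapted morphism. For each such component, the inertia groups above it generate a group acting irreducibly on $H^0(\hX,\hF)$.
\end{enumerate}
If $\Delta_F$ has standard coefficients, there is a cover $X'$, with $X'$ klt, on which $\Delta_F$ is reduced and $\det\cF$ is trivial, and on which $\cF$ has connected holonomy in case {\rm(a)} and is trivial in case {\rm(b)}.
\end{proposition}

\begin{proof}
If $\Delta_F$ has standard coefficients, the cyclic extension on which $v_F$ becomes single-valued defines a cover $\pi:X'\to X$. On it, $\Delta_F$ is reduced and $\det\cF$ is trivial. The variety $X'$ is klt, since $K_{X'}=\pi^*(K_X+\{\Delta_F\})$. If all the coefficients of $\Delta_F$ are $1/2$ or $1$, this cover is mild. Then $\cF$ is stable on all quasi-\'etale covers of $X'$. On one of them the holonomy is connected, and Lemma \ref{berger} gives (a).

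Assume now that a component $P$ of $\Delta_F$ has a coefficient with denominator at least $3$. Let $s$ be an inertia generator at a general point $x$ above $P$, and $\zeta$ its special eigenvalue, of order at least $3$. We start with an observation. If a pseudo-reflection of finite order permutes nontrivially the summands of a direct sum, it has order $2$. Indeed, on a cycle of $\ell$ summands, its eigenvalues are invariant under multiplication by the $\ell$-th roots of unity.

It follows that $\hF$ has no nontrivial decomposition into summands permuted by $\Gamma$. For if $\Gamma_0$ is the kernel of the permutation action, then $\hX/\Gamma_0\to X$ is a mild cover by (iv), and $F$ is not minimal on it.

The sheaf $\hF$ is polystable, since its socle is $\Gamma$-invariant. Choose $\hX$ so that $\det\hF$ is trivial and the number of stable summands is maximal. These summands then remain stable after any finite pull-back. The isotypic components are permuted by $\Gamma$, so $\hF=E\otimes\C^k$ with $E$ stable. As $s$ normalises $\End(\hF)=\End(\C^k)$, it acts on $E_x\otimes\C^k$ as a tensor product. A nontrivial pseudo-reflection can do so only if $k=1$ or $E$ has rank one.

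Suppose $k=1$. The holonomy algebra $\g\subset\mathfrak{sl}(\hF_x)$ is irreducible and normalised by $s$. Write $\hF_x=V_\zeta\oplus V_1$ for the eigenspaces of $s$. Since $1,\zeta,\zeta^{-1}$ are distinct, $\g=\g_-\oplus\g_0\oplus\g_+$, with $\g_+\subset\Hom(V_\zeta,V_1)$, $\g_-\subset\Hom(V_1,V_\zeta)$, and $\g_0$ preserving both eigenspaces. The subspace $V_\zeta\oplus\g_+V_\zeta$ is $\g$-stable, so $\g_+=\Hom(V_\zeta,V_1)$. Dually $\g_-=\Hom(V_1,V_\zeta)$. These generate $\mathfrak{sl}_r$, and we are in case (a).

Suppose that $E$ has rank one. It is torsion, and we may assume that $\hF=\cO\otimes V$ is trivial. Let $N\subset GL(V)$ be generated by the $\Gamma$-conjugates of $s$. Its isotypic components are permuted by $\Gamma$, so there is only one. Since $\zeta$ is a simple eigenvalue, $N$ is irreducible. It is primitive by the observation above. In the classification \cite{ST}, primitive reflection groups of rank at least $5$ contain only reflections of order $2$. So $r\leq4$, and we are in case (b).

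The last assertion follows by taking a quasi-\'etale cover of $X'$. In case (b), note that inertia groups over $X'$ act trivially on $V$, by (iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{irred}]
Apply Proposition \ref{hol} to $F=T_X$ on a dlt model. This gives (2). If the coefficients are standard, case (b) cannot occur, because the cover $X'$ is stable. By (H1), the logarithmic forms on $X'$ and on its covers are the $G$-invariants of $\Lambda^\bullet V^*$. By \cite{GKKP}, equivalent pairs have the same logarithmic forms. This gives (1).
\end{proof}

\subsection{Algebraic foliations}

A foliation is \emph{algebraic} if it is the relative tangent sheaf of a rational map $f:X\dasharrow S$. We always take $f$ dominant, with irreducible general fibre.

\begin{lemma}\label{alg}
Let $(X,\Delta)$ be $\Q$-factorial dlt, and let $F$ be minimal on every quasi-\'etale cover. Then either $F$ is algebraic, or on some quasi-\'etale cover it is spanned by a section of $T_X(-\log D)$.
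\end{lemma}

\begin{proof}
Suppose $\Delta_F\neq0$. Then $F$ has positive degree. For a distribution $0\neq F'\subsetneq F$, minimality gives
$$c_1(F')\cdot H^{n-1}<\Delta_{F'}\cdot H^{n-1}\leq\Delta_F\cdot H^{n-1}=c_1(F)\cdot H^{n-1}.$$
So $F$ has positive minimal slope. It is algebraic by \cite{CP}, Theorem 1.1, applied on a resolution.

Suppose $\Delta_F=0$, so that $\cF=F$. After a quasi-\'etale cover, $\det F$ is trivial and the holonomy is connected. If $F$ has rank one, it is spanned by $v_F$. Otherwise, by Lemma \ref{berger}, $Z$ is the bundle of all lines of $F$. Lemma \ref{flag} and \cite{HP}, Lemma 2.3, then show that $F^*$ is not pseudo-effective: for some $c>0$ we have $H^0(X,S^{[i]}F^*\otimes\cO(jH))=0$ whenever $i>cj>0$. Such a foliation is algebraic (\cite{Dru}, Proposition 8.4, after \cite{CP}).
\end{proof}

The following property of the family of leaves is close to the arguments of \cite{AD}.

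\begin{lemma}\label{graph}
Let $(X,\Delta)$ be $\Q$-factorial dlt, and let $F\neq0$ be the null foliation defined by a map $f:X\dasharrow S$. Let $X_f$ be the normalised graph of $f$. Then $\eta_F=f^*\sigma$ for a multivalued top form $\sigma$ on $S$. Each prime divisor of $X_f$ which dominates $S$ and is exceptional over $X$ is an lc place. Hence the general fibre of $X_f\to S$, with its crepant boundary, is a Calabi--Yau pair.
\end{lemma}

\begin{proof}
The first claim holds because $\eta_F$ is closed with kernel $F$. Let $P$ be a divisor as in the statement. As it dominates $S$, we have
$$0=\nu_P(\eta_F)=\nu_P(v_F)+a(P).$$
We need $\nu_P(v_F)\geq0$. This is a local question on $X$, invariant under finite pull-back. Passing to an index one cover, we may assume that $\det F$ has a generator $v$. Since the divisor of $v_F$ is effective, it suffices to show $\nu_P(v)\geq0$.

Let $r$ be the rank of $F$. The map $P\to X\times S$ is finite. We can thus choose coordinates at a general point of $P$ which consist of coordinates on $S$, of regular functions $x_1,\dots,x_{r-1}$ on $X$, and of an equation $z$ of $P$. Write $v=h\,\partial_{x_1}\wedge\dots\wedge\partial_{x_{r-1}}\wedge\partial_z$. Contracting $v$ with $dx_1\wedge\dots\wedge dx_{r-1}$ shows that $h\partial_z$ is a regular vector field on $X$, tangent to $F$. Its local flow preserves $f$, so it lifts to $X_f$ and preserves the exceptional locus. Hence $z$ divides $h$.
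\end{proof}

The next result plays the part of the splitting results in \cite{Dru}, \S4, and \cite{Cam}, \S3.

\begin{proposition}\label{split}
Let $F_1,F_2$ be complementary algebraic null foliations on a Calabi--Yau pair. Then some cover is equivalent to a product $(L_1,B_1)\times(L_2,B_2)$ of Calabi--Yau pairs, with $F_i$ tangent to the factor $L_i$.
\end{proposition}

\begin{proof}
Pass to a dlt model. Let $f_i:X\dasharrow S_i$ define $F_i$, and let $(L_i,B_i)$ be the general fibre of $X_{f_i}\to S_i$.

By Lemma \ref{graph}, each divisor of $X_{f_1}$ dominating $S_1$ appears on a pair equivalent to $X$. So \eqref{compl} holds at its generic point, and $\cF_2\to f_1^*T_{S_1}$ is an isomorphism there. Over a small enough smooth Zariski open set $U\subset S_1$, local vector fields on $U$ thus lift to regular vector fields on the normal variety $X_{f_1}$, tangent to $F_2$ and to the boundary. Since $F_2$ is integrable and the fibres are compact, their flows make $X_{f_1}|_U$ a flat bundle with fibre $(L_1,B_1)$.

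The monodromy group $\Pi\subset\Aut(L_1)$ preserves the generically finite map $f_2:L_1\dasharrow S_2$. It is therefore finite. On the corresponding \'etale cover $U'\to U$, the bundle becomes $L_1\times U'$. This trivialisation is algebraic, because its graph is a component of the algebraic correspondence defined by $f_2$.

So $X$ is birational to $(L_1\times U')/\Pi$, and $\Pi$ acts faithfully on each factor. Let $X'$ be the normalisation of $X$ in the function field of $L_1\times U'$. By \eqref{compl}, a divisor of $X'$ above $P\not\subset\lfloor\Delta\rfloor$ dominates $L_1$ or $U'$, so its inertia group is trivial. Thus $X'\to X$ is a cover.

Replace $X$ by a dlt model of $X'$. Now $(f_1,f_2)$ is birational, and the argument above applies to both $f_1$ and $f_2$, with trivial monodromy. We get a birational map $X\dasharrow L_1\times L_2$. It identifies $X_{f_1}$ with the product over the generic point of $L_2$, and $X_{f_2}$ with the product over the generic point of $L_1$, boundaries included.

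Each prime divisor of $L_1\times L_2$ dominates a factor, and so lies on one of the $X_{f_i}$. Hence the map is crepant, and by Lemma \ref{graph} its inverse contracts only lc places. Each prime divisor $P\not\subset\lfloor\Delta\rfloor$ of $X$ dominates a factor by \eqref{compl}, and so is not contracted.
\end{proof}

\subsection{A logarithmic Bieberbach theorem}

It remains to treat the flat factor. In the log smooth case the next lemma goes back to Winkelmann \cite{Win}.

\begin{lemma}\label{flat}
The distribution $F_0$ spanned by $H^0(X,T_X(-\log D))$ is null and algebraic. If $F_0=T_X$, the pair is semi-abelian.
\end{lemma}

\begin{proof}
These vector fields are sections of $\hT$, so $F_0$ is null. They form the Lie algebra of the algebraic group $A=\Aut^0(X,\Delta)$, whose general orbits are the leaves of $F_0$.

If $F_0=T_X$, then $n$ generically independent fields form a frame of $\hT$, since $\hT$ has degree zero. This forces $\Delta$ to be reduced and $\dim A=n$. The dual forms are logarithmic on a resolution \cite{GKKP}, hence closed. So $A$ is commutative, and its open orbit is isomorphic to $A$. The frame degenerates in codimension one exactly along $\Delta$. By \eqref{noA1}, $A$ contains no additive subgroup, so it is semi-abelian.
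\end{proof}

\begin{proof}[Proof of Theorem \ref{product}, (1) and (2)]
Consider first a product $L_1\times L_2$ of Calabi--Yau pairs. A null distribution containing $T_{L_2}$ is integrable. It is thus of the form $F\oplus T_{L_2}$, with $F$ null on $L_1$. It follows that minimal distributions on the factors remain minimal on the product, and that the product is polystable if and only if both factors are. Semi-abelian pairs have trivial $\hT$. So a pair with a decomposition as in (1) is polystable.

Conversely, let $(X,\Delta)$ be polystable. We argue by induction on $n$, and freely pass to dlt models. Choose a cover on which $T_X$ is generically the direct sum of the largest possible number of minimal distributions. These remain minimal on all further covers. By Lemma \ref{alg}, after one more cover, those which are not algebraic lie in $F_0$. Hence, generically,
$$T_X=F_0\oplus F_1\oplus\dots\oplus F_k,$$
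where $F_1,\dots,F_k$ are algebraic and minimal on all covers. If only one summand is nonzero, the pair is irreducible or has a semi-abelian cover, by definition or by Lemma \ref{flat}.

Otherwise, note that the direct sum of two algebraic null foliations is algebraic. Indeed it is integrable, and its general leaf is swept out by the leaves of the second foliation through the points of a leaf of the first. So Proposition \ref{split} applies. Both factors are polystable, and we conclude by induction. This proves (1).

Assume now $\lfloor\Delta\rfloor=0$. Replace $X$ by a cover equivalent to $\prod_{j\geq0}(L_j,B_j)$, with $L_0$ semi-abelian and the other factors irreducible. Then $X$ is isomorphic in codimension one to $\prod U_j$, where $U_j$ is the smooth locus of $L_j\setminus\lfloor B_j\rfloor$.

For $j\geq1$, a resolution of $L_j$ has no nonzero holomorphic $1$-form. For its kernel would be null, so $L_j$ would be an elliptic curve. A very ample divisor on $X$ therefore corresponds to an exterior product of line bundles $H_j$ on the $U_j$, and its space of sections is $\bigotimes_jH^0(U_j,H_j)$. So $X$ is the Segre product of the closures $Y_j$ of the images of the $U_j$ under $|H_j|$.

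The $Y_j$ are normal and isomorphic to the $U_j$ in codimension one. With the induced boundaries, they are Calabi--Yau pairs equivalent to the $(L_j,B_j)$. Finally $Y_0$ has no boundary and has trivial tangent sheaf. A log canonical variety with locally free tangent sheaf is smooth \cite{GK}, so $Y_0$ is an abelian variety.
\end{proof}

\subsection{Klt pairs}

We adapt to pairs Bogomolov's Hodge-theoretic argument (\cite{Bog}; see \cite{GKP2} for canonical singularities).

\begin{proof}[Proof of Theorem \ref{product}, (3)]
We may assume that $X$ is $\Q$-factorial. Let $F\neq0$ be null, of rank $r$ and corank $q$. Let $\hX\to X$ be an abelian adapted morphism on which $\omega$ and $\eta=\eta_F$ are single-valued. Let $W$ be an equivariant resolution of $\hX$, with $p:W\to X$. The form $\omega$ is holomorphic on $W$ because the pair is klt, and so is $\eta$ by Lemma \ref{ext}. Let $\chi$ be the character of $\eta$, and $\chi\lambda$ that of $\omega$.

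A local section of $p_*K_W$ of character $\chi$ has order $>-1$ along each prime divisor of $X$. Modulo integers, its divisor is $-(\Delta-\Delta_F)$. So its divisor is at least $-\Delta$, and it is a regular multiple of $\omega$. The same holds for the character $\lambda$, with $\Delta_F$ in place of $\Delta-\Delta_F$. Thus
$$(p_*K_W)^\chi=\omega\cdot(p_*\cO_W)^{\lambda^{-1}},\qquad (p_*K_W)^\lambda=\omega\cdot(p_*\cO_W)^{\chi^{-1}}.$$
In particular $(p_*K_W)^\chi$ is reflexive of rank one. On a $\Q$-factorial klt variety such a sheaf is Cohen--Macaulay (\cite{KM}, Corollary 5.25). We have $R^ip_*K_W=0$ for $i>0$, so duality gives
$$(R^ip_*\cO_W)^{\chi^{-1}}=\mathcal Ext^i\big((p_*K_W)^\chi,\cO_X(K_X)\big)=0\qquad(i>0).$$
Multiplication by $\omega$ is therefore an isomorphism $H^q(W,\cO_W)^{\chi^{-1}}\to H^q(W,K_W)^\lambda$.

The class of $\overline\eta$ is nonzero, hence so is that of $\omega\wedge\overline\eta$. By Serre duality and Hodge symmetry, there is a holomorphic $r$-form $\xi$ on $W$, of character $\lambda$, with $\int_W\omega\wedge\overline\eta\wedge\overline\xi\neq0$. So $\eta\wedge\xi\neq0$, which means that $\xi$ does not vanish on $F$.

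The form $\xi$ is a section of $\Lambda^{[r]}\hT^*$. Indeed, it lies in $z^{1-c}\Omega^r(\log P)$ along a component $P$ of $\Delta_F$ of coefficient $c$, and in $\Omega^r$ along any other divisor. As $\hF$ has degree zero, $\xi$ trivialises $\det\hF$. The map
$$\hT\to\Lambda^{[r-1]}\hF^*\cong\hF,\qquad u\mapsto(\iota_u\xi)|_{\hF},$$
is then a retraction. Its kernel is $\Gamma$-invariant, and defines a null complement of $F$.
\end{proof}

\section{The general version}

We now drop polystability. A \emph{Calabi--Yau fibration} is a dominant rational map $f:(X,\Delta)\dasharrow(S,B)$ of Calabi--Yau pairs, with irreducible general fibre, such that:
\begin{itemize}
\item the foliation $F=\ker df$ satisfies $K_F+\Delta_F\sim_\Q0$;
\item $\eta_F$ is the pull-back of the multivalued volume form of $(S,B)$;
\item each prime divisor $P\not\subset\lfloor\Delta\rfloor$ of $X$ dominates $S$ or a divisor of $S$.
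\end{itemize}
Its general fibre is the Calabi--Yau pair given by Lemma \ref{graph} on a dlt model. It is well defined up to equivalence.

\begin{theorem}\label{tower}
Every Calabi--Yau pair has a mild cover $(X_0,\Delta_0)$ with a sequence of Calabi--Yau fibrations
$$(X_0,\Delta_0)\dasharrow(X_1,\Delta_1)\dasharrow\cdots\dasharrow(X_\ell,\Delta_\ell)=\text{a point},$$
in which the very general fibre of each map is irreducible or has a semi-abelian cover. If $\Delta$ has standard coefficients, so do all the $\Delta_i$.
\end{theorem}

\begin{remark}
Let $X$ be any projective log canonical variety with $K_X\equiv0$. By Theorems \ref{tower} and \ref{irred}, a quasi-\'etale cover of $X$ is an iterated fibration whose fibres are, up to covers, semi-abelian, irreducible Calabi--Yau or irreducible symplectic pairs.
\end{remark}

\subsection{The base}

\begin{lemma}\label{base}
Let $(X,\Delta)$ be $\Q$-factorial dlt. Each algebraic null foliation $F\neq0$ is defined by a Calabi--Yau fibration $f:(X,\Delta)\dasharrow(S,B)$. If $\Delta$ has standard coefficients, so does $B$. Base change by a mild cover of $(S,B)$ gives a mild cover of $(X,\Delta)$, and a Calabi--Yau fibration with the same general fibres.
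\end{lemma}

\begin{proof}
Write $\eta_F=f^*\sigma$, and put $a(Q)=\nu_Q(\sigma)$ for each divisor $Q$ over the space of leaves. If $\ord_P$ restricts to $e\cdot\ord_Q$, then $\nu_P(\eta_F)=e\,a(Q)$. So $a(Q)\geq0$ for all $Q$.

Call $Q$ \emph{visible} if $P$ can be taken to be a prime divisor of $X$. Such a $P$ is invariant, so $\nu_P(v_F)=0$ and
\begin{equation}\label{mult}
a(P)=e\,a(Q).
\end{equation}
In particular $a(Q)\leq1$ if $Q$ is visible.

On a given model of the space of leaves, all but finitely many prime divisors are visible, and only finitely many visible divisors are missing. We can thus choose a smooth projective model $\widetilde S$ containing all visible divisors, on which
$$\widetilde B=\sum_{Q\ \rm visible}(1-a(Q))\,Q+\sum_{Q\ \rm invisible}Q$$
has simple normal crossing support. Then
$$K_{\widetilde S}+\widetilde B\sim_\Q E:=\sum_{Q\ \rm invisible}a(Q)\,Q.$$
The pull-back of $E$ to a resolution of $X\dasharrow\widetilde S$ is exceptional over $X$. So $E$ has numerical dimension zero (\cite{Nak}, V.2.7). For a dlt pair of numerical log Kodaira dimension zero, a minimal model program with scaling terminates, and the adjoint class of its outcome is numerically trivial \cite{Gon11}. Here it contracts exactly the components of $E$. Its outcome $(S,B)$ is a Calabi--Yau pair with volume form $\sigma$, on which all visible divisors appear. This proves the first claim, and the second follows from \eqref{mult}.

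Let $S'\to S$ be mild. Its base change can ramify along a divisor $P\not\subset\lfloor\Delta\rfloor$ only if $P$ lies over a divisor $Q$ with $a(Q)=1/2$, and then with index at most $2$. By \eqref{mult}, either $e=1$ and $P$ has coefficient $1/2$, or $e=2$ and there is no ramification, by Abhyankar's lemma. So the base change is mild. It preserves the conditions defining a Calabi--Yau fibration, and the general fibres.
\end{proof}

\subsection{The fibres}

\begin{proposition}\label{fibre}
Let $F$ be an algebraic null foliation which is minimal on every mild cover. Then the very general fibre $(L,B_L)$ of the map $f:X\dasharrow S$ defining $F$ is irreducible or has a semi-abelian cover.
\end{proposition}

\begin{proof}
We may assume that $F$ has rank $r\geq2$. Define $L$ on one dlt model. Then pass to a higher dlt model containing the lc places of Lemma \ref{graph}, so that $\hF$ restricts in codimension one to the orbifold tangent sheaf of $L$. We distinguish the two cases of Proposition \ref{hol}.

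\emph{Case {\rm(b)}.} If $\Delta_F$ has standard coefficients, $\cF$ is trivial on a cover of $X$. The induced cover of $L$ is semi-abelian by Lemma \ref{flat}.

Otherwise, let $P$ be a component of $\Delta_F$ with a non-standard coefficient. Write $\hF=\cO\otimes V$. A null distribution on a cover $L'$ of $L$ gives, after a finite pull-back, a saturated subsheaf of degree zero of $\cO\otimes V$, that is, a subspace of $V$. Each divisor of $\hX$ above $P$ is transverse, so it meets the general leaf in $\hX$. Since $L'\to L$ is unramified over $P\cap L$, the subspace is stable under all inertia groups above $P$. It is thus $0$ or $V$, and $L$ is irreducible.

\emph{Case {\rm(a)}.} Suppose that a cover $L'$ of $L$ has a null distribution of corank $q$, with $0<q<r$. Let $\eta$ be its form. Let $U\subset L'$ and $\chi$ be as in Step 3 of the proof of Proposition \ref{null}, and let $U'\to U$ be the cyclic cover defined by $\chi$. The forms considered in $(*)$, among which is $\eta$, are the $\chi$-eigenspace of the top Hodge piece $F^qH^q(U',\C)$.

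Since $L$ is very general, these data spread out over a smooth projective variety $S'$, generically finite over $S$. We may assume that the local monodromies, around a normal crossing divisor of $S'$, are unipotent. The canonical extension of the top Hodge piece of such a variation of mixed Hodge structure is nef (\cite{FFS}, Theorem 3). So its $\chi$-eigenbundle $\cH$ is nef.

Choose $\hX$ so that its function field contains that of the family of the $U'$. Evaluating forms on the leaves gives a nonzero map
$$\Phi:f^*\cH\to\Lambda^q\hF^*,$$
which is regular on a big open subset of $\hX$. Along divisors dominating $S$, this follows from $(*)$. The other divisors are invariant, so sections of $\hF$ are logarithmic vector fields along them, tangent to the fibres. After blowing up $S'$, these divisors lie over divisors of $S'$, where sections of the canonical extension are relative logarithmic forms \cite{SZ}. So $\Phi$ is regular there too.

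Suppose first that $\Delta_F$ has a non-standard coefficient $c$. The holonomy is then $SL_r$, and $\Lambda^{[q]}\hF^*$ is stable of degree zero. The image of $\Phi$ has nonnegative degree, so $\Phi$ is onto in codimension one. But along a divisor of coefficient $c$, the forms of $(*)$ all lie in $\Omega^q$, or all lie in $z^{1-c}\Omega^q(\log)$. As $0<q<r$, neither sheaf generates $\Lambda^q\hF^*$. This is a contradiction.

Suppose now that $\Delta_F$ has standard coefficients. Let $X'$ be the cover given by Proposition \ref{hol}, and let $\hX$ dominate it. A nonzero decomposable $q$-form is not invariant under $SL_r$ or $Sp_r$. So there is a stable summand $E$ of $\Lambda^{[q]}\cF$ on $X'$, with nontrivial connected holonomy, such that the component of $\Phi$ in the pull-back of $E^*$ is nonzero. Let $Z$ be the bundle of closed orbits of $E$, and $\widehat Z$ its pull-back to $\hX$. Since the closed orbit spans the fibre of $E$, we get a nonzero map from the pull-back of $\cH$ to $\cO_{\widehat Z}(1)$.

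On a suitable smooth projective model of $\widehat Z$, this map factors through a line bundle quotient of the pull-back of $\cH$, which is nef. So $\cO_{\widehat Z}(1)$ carries a singular metric with semipositive curvature. The product of its conjugates gives such a metric on a power of $\cO_Z(1)$, over a big open subset of $X'$. This contradicts Lemma \ref{flag}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tower}]
We argue by induction on $n>0$, freely passing to dlt models. Among all mild covers, choose one with a nonzero null distribution $F$ of the smallest possible rank. Then $F$ is minimal on every further mild cover.

If $F$ is algebraic, Proposition \ref{fibre} describes its fibres. If not, by Lemma \ref{alg} we have $F_0\neq0$ on a quasi-\'etale cover, and we replace $F$ by $F_0$. The group $\Aut^0(X,\Delta)$ then acts on the general fibre with an open orbit, preserving its boundary. This fibre is semi-abelian by Lemma \ref{flat}.

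In both cases, Lemma \ref{base} gives a Calabi--Yau fibration onto a pair $(S,B)$ of smaller dimension. By induction, a mild cover of $(S,B)$ has a tower as required. Base change to this cover concludes the proof.
\end{proof}

\subsection{Examples}\label{sex}

\begin{enumerate}
\item Let $M$ be an ample line bundle on an elliptic curve, $X=\PP(\cO\oplus M)$, and $\Delta$ the sum of the two natural sections. Then $T_X(-\log\Delta)$ is the pull-back of the Atiyah extension of $M$, which does not split. The pair is not polystable, so the tower cannot be replaced by a product. There are such examples with $\Delta=0$ \cite{BFPT}, and with $X\setminus\Delta$ simply connected (\cite{Gue}, Theorem D).

\item Blow up the twelve points cut on a smooth plane cubic $C$ by a general quartic, and contract $C$. We get a surface with trivial canonical class which is log canonical but not klt. A null foliation of rank one on a cover would give a nonzero logarithmic $1$-form on a finite \'etale cover of $\PP^2\setminus C$. This is impossible, since $\pi_1(\PP^2\setminus C)$ is finite. So the surface is irreducible. Many examples of higher dimension are in \cite{Gue}, \S3.

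\item Let $(\PP^n,\Delta)$ be a klt Calabi--Yau pair in which no component of $\Delta$ has a standard coefficient. It has no nontrivial cover and is not a product. It is thus irreducible by Theorem \ref{product}, and its restricted holonomy is $SL_n$ if $n\geq5$.

For $n=4$, take $\PP^4=\{x_1+\dots+x_6=0\}\subset\PP^5$ and $\Delta=\frac13\sum_{i<j}\{x_i=x_j\}$. The periods of $\prod_i(t-x_i)^{-1/6}dt$ form a parabolic Lauricella system \cite{CHL}. They give flat coordinates outside $\Delta$, one of which behaves like $z^{2/3}$ along each component. The linear monodromy is unitary and preserves an Eisenstein lattice, so it is finite. The differentials of these coordinates then trivialise $\hT^*$ for a suitable $\hX$. The bound $4$ in Theorem \ref{irred} is therefore attained.
\end{enumerate}

\end{document}
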